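# The finite groups that act freely and homologically trivially on $S^n\times S^n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which finite groups act freely, smoothly and homologically trivially on a product of two spheres of the same dimension. They include every rank two group of odd order and every rank two $p$-group. For $p\ge5$ we also find all the dimensions in which a non-metacyclic rank two $p$-group acts. This disproves a conjecture of Hambleton and Ünlü.

## 1. Introduction

A finite group has *rank at most two* if it contains no subgroup $(\mathbb Z/p)^3$. By Conner and Heller [C, He], this is necessary for a free action on a finite complex homotopy equivalent to $S^n\times S^n$. Hambleton and Ünlü [HU1, HU2] asked which rank two groups act freely and smoothly on $S^n\times S^n$ for some $n\geq 1$.

For an odd prime $p$, put $\omega=e^{2\pi i/p}$ and
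$$\Gamma_p=\langle a,b,S^1\mid S^1\text{ central},\ a^p=b^p=1,\ [a,b]=\omega\rangle .$$
For $k\ge3$, let $P(k)\subset\Gamma_p$ be generated by $a$, $b$ and the $p^{k-2}$-th roots of unity. For $k\ge4$ and $\epsilon$ prime to $p$, let
$$B(k,\epsilon)=\langle a,b,c\mid a^p=b^p=c^{p^{k-2}}=[b,c]=1,\ [a,c]=b,\ [a,b]=c^{\epsilon p^{k-3}}\rangle .$$
For $p\ge5$, the $P(k)$ and $B(k,\epsilon)$ are all the non-metacyclic $p$-groups of rank two [B].

### Previous results

* In [HU1], $\Gamma_3$ is shown to act freely on $S^5\times S^5$, and the odd order subgroups of $G_2$ on $S^{11}\times S^{11}$.
* In [HU2], every *finite* subgroup of $\Gamma_p$ is shown to act freely on $S^{2p-1}\times S^{2p-1}$. That paper conjectures that, for $p>3$, a rank two $p$-group acting freely and smoothly on some $S^{2pr-1}\times S^{2pr-1}$ is metacyclic or lies in $\Gamma_p$.
* Metacyclic groups and certain $2$-subgroups of $Sp(2)$ act on some $S^n\times S^n$ (see [HU2]). So do products of two groups with periodic cohomology [H].
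* The groups $A_4$ [O] and $(\mathbb Z/p)^2\rtimes SL_2(p)$ [OY] do not act.
* A non-abelian $p$-group, $p$ odd, can act only if $2p\mid n+1$ (Lewis [L]; see also [HU2]).

If the two dimensions may differ, every rank two $p$-group acts freely and smoothly [UY].

### New results

An action is *homologically trivial* if it is trivial on integral homology. Call the $p+1$ subgroups of order $p$ in $(\mathbb Z/p)^2$ its *lines*.

**Theorem 1.** *For a finite group $G$ the following are equivalent.*

1. *$G$ acts freely, smoothly and homologically trivially on $S^n\times S^n$ for some $n\ge1$.*
2. *$G$ acts freely and homologically trivially on a finite complex homotopy equivalent to $S^n\times S^n$ for some $n\ge1$.*
3. *$G$ has rank at most two, and for every prime $p$ and every subgroup $E\cong(\mathbb Z/p)^2$, the normalizer $N_G(E)$ is not transitive on the lines of $E$.*

**Corollary 2.** *Let $G$ have odd order, or be supersolvable (for example, a $p$-group for any prime $p$). Then $G$ acts freely and smoothly on some $S^n\times S^n$ if and only if it has rank at most two.*

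Indeed, for odd $p$ a group of odd order cannot be transitive on $p+1$ lines, and a supersolvable $N_G(E)$ fixes a line.

**Theorem 3.** *For every odd prime $p$ and every $r\ge1$, the Lie group $\Gamma_p$ and all the groups $B(k,\epsilon)$ act freely and smoothly on $S^{2pr-1}\times S^{2pr-1}$.*

Thus the conjecture of [HU2] fails for every $p>3$ and every $r$. Together with [B] and [L], Theorem 3 shows that for $p\ge5$ a non-metacyclic rank two $p$-group acts freely on $S^n\times S^n$ exactly when $2p\mid n+1$.

Homological triviality is the standing convention of [HU2], and it is a mild restriction. If $n$ is even, a free action forces $|G|\le4$. If $n$ is odd, the Lefschetz theorem gives $\det(1-g_*)=0$ on $H_n=\mathbb Z^2$, so a subgroup of index at most two acts homologically trivially. Without this convention, the only groups left undecided here are those that fail (3) but have an index two subgroup satisfying it.

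**Sources of the methods.** Sphere bundles over representation spheres were used in [AS, ADU, UY]. Gluing characters one prime at a time follows Jackson [J]. The obstruction extends Oliver's Steenrod algebra argument [O]. The reduction of the surgery problem to hyperelementary subgroups follows Madsen–Thomas–Wall [MTW]. The main new ingredients are virtual representations whose dimension exactly matches the base sphere (§§2, 4) and two explicit algebraic null-cobordisms (§§7, 8).

Representations are unitary. A virtual representation is *genuine* if it is the class of a representation. A representation $V$ is *free* if the action on its unit sphere $S(V)$ is free. The *singular set* of an action is the set of points with nontrivial isotropy.

## 2. Equivariant bundles and the proof of Theorem 3

**Lemma 2.1.** *Let a finite group $K$ act smoothly on a closed manifold $Y$ of dimension at most $2d$. Let $W=W^+-W^-$ be a virtual representation of dimension $d$. Suppose that for each component $\Sigma_0$ of the singular set, the restriction of $W$ to the stabilizer of $\Sigma_0$ is genuine, and is free on the isotropy group of each point of $\Sigma_0$. Then there is a smooth complex $K$-vector bundle $\xi$ of rank $d$ over $Y$ such that $\xi\oplus W^-\cong W^+$ and $K$ acts freely on $S(\xi)$.*

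*Proof.* Choose one component in each orbit of components, and a linear injection $W^-\to W^+$ equivariant for its stabilizer. Translating by $K$ gives a locally constant $K$-map from the singular set to the space $\operatorname{Inj}(W^-,W^+)$ of linear injections.

This space is $2d$-connected, and $Y$ is obtained from the singular set by attaching free cells. So the map extends equivariantly over $Y$. Make it smooth by approximation and averaging, and let $\xi$ be its cokernel. The fibre at $y$ is $W|_{K_y}$, which is free. ∎

If $Y=S^{2d-1}$, then $S(\xi)$ is diffeomorphic to $S^{2d-1}\times S^{2d-1}$, because $\pi_{2d-2}U(d)=0$.

**Lemma 2.2.** *Let $P$ be a $p$-group of rank at most two, $Z$ a central subgroup of order $p$, and $V$ a $d$-dimensional representation with $V^Z=0$. The singular set of $S(V)$ is the disjoint union of the $S(V^H)$, over the subgroups $H\ne Z$ of order $p$. Lemma 2.1 applies to $Y=S(V)$ provided that, for each such $H$, the restriction $W|_{N_P(H)}$ is genuine and has no nonzero $H$-fixed vector.*

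*Proof.* A nontrivial isotropy group $L$ meets $Z$ trivially, so $L\times Z\le P$ and $L$ has rank one. Hence $L$ has a unique subgroup $H$ of order $p$. This proves disjointness, and shows that a nonempty $S(V^H)$ has stabilizer $N_P(H)$. A representation of $L$ without $H$-fixed vectors is free. ∎

*Proof of Theorem 3 for $\Gamma_p$.* Let $V$ be the sum of $r$ copies of the $p$-dimensional irreducible representation on which $S^1$ acts by scalar multiplication. Then $K=\Gamma_p/S^1\cong(\mathbb Z/p)^2$ acts on the projective space $\mathbb P(V)$.

For $g\in\Gamma_p\setminus S^1$, the fixed set of its image $\bar g\in K$ is the union of the projectivized eigenspaces of $g$. Any element of $K\setminus\langle\bar g\rangle$ moves each eigenspace to a different one. So these projective spaces are the components of the singular set, and each has stabilizer of order $p$.

For each line $H$ of $K$, choose a character $\chi_H$ with kernel $H$, and put
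$$W=r\Big(\sum_H\chi_H-1\Big).$$
Then $\dim W=pr$. On any line exactly one $\chi_H$ is trivial, so $W$ restricts to a genuine free representation there.

Apply Lemma 2.1 to $\mathbb P(V)$ and pull the bundle back to $S(V)$. An element of $\Gamma_p$ fixing a point of the resulting sphere bundle must lie in $S^1$, which acts freely on $S(V)$. This gives a free action on $S^{2pr-1}\times S^{2pr-1}$. ∎

*Proof of Theorem 3 for $P=B(k,\epsilon)$.* The subgroup $T=\langle b,c\rangle$ is abelian of index $p$, and $C_T(g)=\langle c^p\rangle$ for every $g\notin T$. In particular $P$ has rank two. Put $Z=\langle c^{p^{k-3}}\rangle$. Choose characters $\lambda,\mu$ of $T$ with $\lambda|_Z\ne1$, $\mu(c)=1$ and $\mu(b)=\omega$. Let $\chi$ be a nontrivial character of $P/T$. Set
$$V=r\operatorname{Ind}_T^P\lambda,\qquad W=r(\operatorname{Ind}_T^P\mu+\chi-1).$$
Both have dimension $pr$, and $V^Z=0$. Let $H\ne Z$ have order $p$.

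If $H\le T$, then $N_P(H)=T$, and $W|_T=r(\operatorname{Ind}\mu)|_T$ is genuine. Here $Z$ acts trivially and $b$ acts by $\omega$, so $H$ has no fixed vectors.

If $H\not\le T$, then $N_P(H)=H\times\langle c^p\rangle$. On this group $\operatorname{Ind}\mu$ is the regular representation of $H$, with $c^p$ acting trivially. Its trivial summand cancels the term $-1$, and $\chi|_H\ne1$. Again the restriction is genuine without $H$-fixed vectors.

Lemma 2.2 now gives the action. ∎

## 3. Necessity

In Theorem 1, (1) implies (2) by equivariant triangulation. To prove that (2) implies (3), let $R=\mathbb F_p[x,y]$. Let $\mathcal P$ be the ring endomorphism of $R$ with $\mathcal Px=x+x^p$ and $\mathcal Py=y+y^p$.

**Lemma 3.1.** *Let $N\le GL_2(\mathbb F_p)$ be transitive on lines. Then there are no coprime $N$-invariant forms $f_1,f_2\in R$ of the same degree $d\ge1$ such that the ideal $(f_1,f_2)$ is $\mathcal P$-stable.*

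*Proof.* First, every invariant form $h$ of degree $p-1$ is zero. By transitivity $h$ takes a constant value $c$ on $\mathbb F_p^2\setminus0$. Since $\deg h<2(p-1)$, the sum of its values over $\mathbb F_p^2$ is zero, so $c=0$. Thus $h$ vanishes on $p+1$ lines, and $h=0$.

Now take a counterexample with $d$ minimal. Some nonzero linear combination of $f_1,f_2$ vanishes on a given line, and hence on all lines. So $d\ge p+1$.

The part of $\mathcal P$ raising degree by $p-1$ is the derivation $\delta=x^p\partial_x+y^p\partial_y$. Write $\delta f_i=\sum_jh_{ij}f_j$ with $\deg h_{ij}=p-1$. The $h_{ij}$ are unique, because $f_1,f_2$ are coprime and $p-1<d$. Hence they are invariant, and so zero.

Combining $\delta f_i=0$ with Euler's identity gives
$$(xy^p-x^py)\,\partial_xf_i=d\,y^pf_i,\qquad (xy^p-x^py)\,\partial_yf_i=-d\,x^pf_i .$$
If $p\nmid d$, then $xy^p-x^py$ divides both $f_i$, a contradiction. If $p\mid d$, both partial derivatives vanish, so $f_i=g_i^p$ with $g_1,g_2$ coprime and invariant. Since $R$ is free over its subring of $p$-th powers, $(\mathcal Pg_i)^p\in(g_1^p,g_2^p)$ implies $\mathcal Pg_i\in(g_1,g_2)$. This contradicts minimality. ∎

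*Proof that (2) implies (3).* The rank condition is the Conner–Heller theorem. Let $Y$ be the complex, and let $E\cong(\mathbb Z/p)^2$ be a subgroup. By the Lefschetz theorem $n$ is odd, say $n=2d-1$.

The image of $H^{\rm even}(E;\mathbb Z)$ in $H^*(E;\mathbb F_p)$ is a polynomial ring $R$ on two classes of degree two. The ring $H^*(E;\mathbb F_p)$ is free over $R$, and the total Steenrod operation restricts to $\mathcal P$. All of this also holds for $p=2$.

A basis of $H^n(Y;\mathbb Z)$ transgresses to two classes in $H^{2d}(G;\mathbb Z)$. These restrict to $N_G(E)$-invariant forms $f_1,f_2\in R$ of polynomial degree $d$.

In the mod $p$ spectral sequence of $Y\to Y/E\to BE$, the differential $d_{n+1}$ is the Koszul differential of $(f_1,f_2)$. No later differential affects the middle row. If $f_1,f_2$ were not coprime, the first Koszul homology, and hence $H^*(Y/E;\mathbb F_p)$, would be infinite-dimensional. So they are coprime, and
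$$H^*(Y/E;\mathbb F_p)=H^*(E;\mathbb F_p)/(f_1,f_2).$$
The ideal $(f_1,f_2)\subset R$ is therefore $\mathcal P$-stable. By Lemma 3.1, $N_G(E)$ is not transitive on lines. ∎

In the rest of the paper, $G\ne1$ satisfies (3), and we prove (1).

## 4. Local data

Fix a prime $p$ dividing $|G|$ and a Sylow $p$-subgroup $P$. Let $A$ be the subgroup of elements of order dividing $p$ in the centre of $P$, and let $N=N_G(A)$.

**Lemma 4.1.** *The map $BN\to BG$ is a $\mathbb Z_{(p)}$-homology equivalence. Moreover one of the following holds.*

* **(I)** *$N$ has a normal subgroup $Z\le A$ of order $p$, and $P$ contains no other $G$-conjugate of $Z$.*
* **(II)** *$p$ is odd, $A\cong(\mathbb Z/p)^2$, and $A$ contains every element of order $p$ in $P$.*

*Proof.* We first show that $A$ is the only conjugate of $A$ in $P$. If $A$ has rank two, it contains every element of order $p$ in $P$, so this is clear.

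Suppose that $|A|=p$ and that $A'\le P$ is a different conjugate. Put $E=AA'$. Since $E$ is not central in $P$, the subgroup $C_P(E)$ is properly contained in its normalizer in $P$. By the rank condition $E$ is characteristic in $C_P(E)$, so $N_P(E)\ne C_P(E)$. Hence some element of $N_G(E)$ fixes the line $A$ and permutes the other $p$ lines cyclically.

A Sylow $p$-subgroup of $C_G(A')$ containing $E$ is Sylow in $G$, so the same argument applies to $A'$. The two elements obtained generate a group transitive on lines, contradicting (3).

Now suppose $Q,Q^g\le P$. Both $A$ and $A^{g^{-1}}$ centralize $Q$. Choose $c\in C_G(Q)$ so that $A^c$ and $A^{g^{-1}}$ lie in a common $p$-subgroup. They are then equal, so $cg\in N$. Thus $N$ controls $p$-fusion, and the stable element theorem gives the homology equivalence.

It remains to consider $p=2$ with $|A|=4$. Then $N$ acts on $A$ through a group of odd order, which is trivial by (3). Any line $Z$ of $A$ satisfies (I), by control of fusion. ∎

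When $|G|$ is even, **$z$ denotes the generator of $Z$ for the prime $2$**. Each Sylow $2$-subgroup contains exactly one conjugate of $z$.

We next define a representation $V_0$ and a virtual representation $W_0$ of $N$, both of dimension $d_0$. The integer $d_0$ is sufficiently divisible and is the same for all primes. We suppress $p$ from the notation.

*Case (I).* Let $V_0$ be a multiple of the representation induced from the sum of the nontrivial characters of $Z$. Let $W_0$ have character $d_0w$, where
$$w(g)=\begin{cases}1&g\in Z,\\ -1/(p-1)&g\notin Z,\ g\text{ of order }p,\\ 0&\text{otherwise.}\end{cases}$$
This class function is rational and depends only on $\langle g\rangle$. So its inner products with irreducible characters are rational, and a multiple of it is a virtual character.

*Case (II).* By (3), the lines of $A$ can be partitioned into two nonempty $N$-invariant sets. For each set, induce to $N$ the sum of the characters of $A$ whose kernels lie in that set. Let $V_0$ and $W_0$ be multiples of these two representations.

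**Lemma 4.2.**

(a) *In case (I), let $H\ne Z$ be a subgroup of order $p$ in $N$. Then $W_0|_{N_N(H)}$ is genuine and has no nonzero $H$-fixed vector.*

(b) *Let $L\le P$ have a unique subgroup $H$ of order $p$. Then $V_0|_L$ and $W_0|_L$ are genuine. One is free, and the other has a nonzero $L$-fixed vector. In case (I), $W_0|_L$ is the free one exactly when $H\ne Z$.*

*Proof.* (a) If $g\in N_N(H)$ has order $p$, then $\langle g,H,Z\rangle$ is elementary abelian, so $g\in HZ$. Thus $w|_{N_N(H)}$ is supported on the normal subgroup $HZ$. It is therefore a positive multiple of the class function induced from $w|_{HZ}$. Finally, $(p-1)w|_{HZ}$ is the sum of the nontrivial characters of $HZ/Z$.

(b) Both characters, restricted to $L$, are supported on $H$. So they are positive multiples of the characters induced from their restrictions to $H$. For $L=H$ the assertions follow directly from the definitions. ∎

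Choose a positive multiple $t$ of $2\prod_{K\le G}|\widetilde K_0(\mathbb ZK)|$. (These groups are finite by Swan's theorem.) Put
$$V=tV_0,\qquad W=tW_0,\qquad d=td_0,\qquad n=2d-1 .$$

## 5. A finite Poincaré complex

A simply connected space $Y$ is the homotopy pullback, over $Y_{\mathbb Q}$, of its localizations $Y[1/|G|]$ and $Y_{(p)}$ for $p\mid|G|$. For $K\le G$, the space $BK$ is $\mathbb Z[1/|G|]$-acyclic. So, naturally in $K$,
$$\operatorname{Map}_*(BK,Y)\simeq\prod_{p\mid|G|}\operatorname{Map}_*(BK,Y_{(p)}).\tag{5.1}$$

By (5.1) and Lemma 4.1, there are a complex vector bundle $\mathcal V_0$ and a virtual bundle $\mathcal W_0$ over $BG$, both of rank $d_0$, whose restrictions to each $BN$ agree $p$-locally with $V_0$ and $W_0$. Over $BP$ they agree integrally. Put $\mathcal V=t\mathcal V_0$ and $\mathcal W=t\mathcal W_0$. Let $S\to BG$ be the sphere bundle of $\mathcal V$.

For a space over $BG$, a subscript $K$ denotes its pullback to $BK$. For a $K$-space, the subscript $hK$ denotes the Borel construction.

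**Proposition 5.1.** *There is a complex vector bundle $\xi$ of rank $d$ over $S$ whose sphere bundle $X$ has the following properties.*

(a) *For each chosen Sylow subgroup $P$, the restriction of $\xi$ to $S_P=S(V)_{hP}$ is the Borel construction of a smooth $P$-vector bundle over $S(V)$. The group $P$ acts freely on the sphere bundle $M_P$ of that bundle.*

(b) *If $L\le P$ has at most one subgroup of order $p$, then $\xi|_{S_L}$ is the bundle associated with $W|_L$. So $X_L\cong(S(V)\times S(W))_{hL}$.*

(c) *If $K=L\times\langle z\rangle\le G$ with $L$ cyclic of odd prime power order, then $X_K$ is homotopy equivalent to a closed smooth manifold.*

*Proof.* For a space $T$ over $BU$ and a ring $R\subset\mathbb Q$, let $\operatorname{Lift}_R(T)$ be the space of lifts of $T\to BU_R$ to $BU(d)_R$. Since $U/U(d)$ is $2d$-connected, obstruction theory gives:

> **(O)** If $T'\to T$ satisfies $H^i(T,T';J)=0$ for all $i\ge2d$ and all $R$-modules $J$, then the homotopy fibres of $\operatorname{Lift}_R(T)\to\operatorname{Lift}_R(T')$ are nonempty and simply connected.

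Regard $S_K$ as a space over $BU$ by means of $\mathcal W$. If $|K|$ is invertible in $R$, then (O) applies to $\emptyset\to S_K$. The localization pullback therefore gives
$$\pi_0\operatorname{Lift}_{\mathbb Z}(S_K)=\prod_{p\mid|K|}\pi_0\operatorname{Lift}_{\mathbb Z_{(p)}}(S_K).\tag{5.2}$$

The fibrewise $p$-localizations of $S_N$ and $S(V)_{hN}$ agree. So $S$ and $S(V)_{hN}$ are connected by $\mathbb Z_{(p)}$-homology equivalences over $BU_{(p)}$. To define $\xi$, it suffices to give a $p$-local lift of $W$ over $S(V)_{hN}$ for each $p$.

In case (II), take the lift given by the genuine representation $W$. Then (a) and (b) hold with $M_P=S(V)\times S(W)$, by (5.2) and Lemma 4.2(b).

In case (I), write $W=W^+-W^-$. Let $\Sigma$ be the abstract disjoint union of the $S(V^H)$, over all subgroups $H\ne Z$ of order $p$ in $N$. Lemma 4.2(a) provides a locally constant $N$-map $\Sigma\to\operatorname{Inj}(W^-,W^+)$. Its cokernel is a lift over $\Sigma_{hN}$, which we call *standard*. Up to homotopy it does not depend on the choices, since spaces of equivariant complex linear injections are connected.

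For $L\le P$, let $\Sigma(L)\subset\Sigma$ be the union of the pieces with $H\le L$. This is the singular set of $L$ in $S(V)$, by Lemma 2.2. It is also the singular set of $L$ in $\Sigma$. Indeed, suppose $H'\le L$ has order $p$ and fixes a point of the piece indexed by $H$. Then $H'$ normalizes $H$, and $HH'$ meets $Z$ trivially, so the rank condition forces $H'=H$.

Thus $S(V)$ and $\Sigma$ are obtained from $\Sigma(L)$ by attaching free $L$-cells, of dimension at most $n$ and at most $n-1$ respectively. This has two consequences.

* Statement (O) applies to $\Sigma(L)_{hL}\to S(V)_{hL}$ for every $R$. So a lift over $S_L$ is determined by its restriction to $\Sigma(L)_{hL}$.
* Statement (O) applies to $\Sigma_{hP}\to S(V)_{hP}$, by the exact sequence of a triple. By transfer, it applies to $\Sigma_{hN}\to S(V)_{hN}$ with $R=\mathbb Z_{(p)}$.

By the second point the standard lift extends $p$-locally over $S(V)_{hN}$. This completes the definition of $\xi$.

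The bundle supplied by Lemmas 2.1, 2.2 and 4.2(a) is standard over $\Sigma(P)$. For $L$ as in (b), the lift given by $W|_L$ is standard over $\Sigma(L)$. The first point and (5.2) now give (a) and (b).

For (c), conjugate $L$ into the chosen Sylow subgroup to obtain representations $V|_L$ and $W|_L$. Extend them to representations $V_1$ and $W_1$ of $K$ by letting $z$ act as $-1$ and $+1$ respectively. Then $K$ acts freely on $S(V_1)\times S(W_1)$.

Since $K$ is cyclic, the inclusion of its Sylow $q$-subgroup is a $\mathbb Z_{(q)}$-homology equivalence for each $q$. By (5.1), $\mathcal V$ and $\mathcal W$ restrict to $V_1$ and $W_1$ over $BK$. The lifts $\xi$ and $W_1$ agree over both Sylow subgroups, by the proof of (b), and so they agree by (5.2). Hence $X_K\simeq(S(V_1)\times S(W_1))/K$. ∎

The fibre of $X\to BG$ is $S^n\times S^n$. Thus $\pi_1X=G$, and the universal cover $\widetilde X$ is homotopy equivalent to $S^n\times S^n$. Both sphere bundles are oriented, so $G$ acts unipotently on $H_*(\widetilde X)$. Since $G$ is finite, it acts trivially.

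Call a complex over a group ring *perfect* if it is equivalent to a bounded complex of finitely generated projective modules. Call it *finite* if these modules can be taken free. A perfect complex is finite exactly when its class in $\widetilde K_0$ vanishes. A complex with finitely generated total homology is perfect if it is perfect over each Sylow subgroup, because projectivity of a high syzygy can be tested there.

Write $\mathcal V=\mathcal V'\oplus\mathcal V'$ with $\mathcal V'=(t/2)\mathcal V_0$, and similarly $V=V'\oplus V'$. Let $X'\subset X$ be the open set on which the first $\mathcal V'$-coordinate is nonzero. Put
$$C=C_*(\widetilde X),\qquad D=C_*(\widetilde X,\widetilde X'),$$
where tildes denote preimages in $\widetilde X$.

**Lemma 5.2.** *The $\mathbb ZG$-complexes $C$ and $D$ are finite.*

*Proof.* Let $X^i$ be the part of $X$ lying over $S(i\mathcal V_0)$. By Proposition 5.1(a), $C_*(\widetilde X^1)$ is perfect.

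The complement of $S((i-1)\mathcal V_0)$ in $S(i\mathcal V_0)$ is a complex vector bundle over the sphere bundle of the last summand. The inclusions of the various summands in $\mathcal V$ are isotopic. By the Thom isomorphism, $C_*(\widetilde X^i,\widetilde X^{i-1})$ is therefore an even shift of $C_*(\widetilde X^1)$. So
$$[C_*(\widetilde X^i)]=i\,[C_*(\widetilde X^1)]\in\widetilde K_0(\mathbb ZG).$$
This vanishes for $X=X^t$ and for $X'\simeq X^{t/2}$. ∎

By Wall's finiteness theorem [W1], $X$ has the homotopy type of a finite complex. It is an oriented Poincaré complex of dimension $2n$, since its finite cover $\widetilde X$ is one and $G$ preserves the orientation. This already proves (2). To obtain a smooth action we use surgery.

## 6. The surgery problem

### A normal map

Let $T=\mathcal V\oplus\xi-\mathbb R^2$ be the stable vertical tangent bundle of $X\to BG$. The fibrewise Pontryagin–Thom collapse is an element of $\pi_0\big((\widetilde X^{-T})^{hG}\big)$. The spectrum $\widetilde X^{-T}$ is built from finitely many free $G$-cells, so the norm map
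$$X^{-T}=(\widetilde X^{-T})_{hG}\longrightarrow(\widetilde X^{-T})^{hG}$$
is an equivalence (see [K]). We obtain an element of $\pi_0(X^{-T})$. By transversality it is represented by a normal map $Y\to X$ from a closed smooth $2n$-manifold.

Under the norm equivalence, restriction to a subgroup corresponds to passage to a cover. For a free smooth action, the equivariant collapse corresponds to the collapse of the quotient manifold. Hence the cover $Y_P\to X_P$ is normally bordant to the homotopy equivalence $M_P/P\to X_P$. In particular $Y\to X$ has degree one, and its universal cover is normally bordant to the identity of $S^n\times S^n$.

Let $\theta_K\in L^h_{2n}(\mathbb ZK)$ be the surgery obstruction of $Y_K\to X_K$. We have just seen that
$$\theta_K=0\quad\text{if }K\text{ has prime power order.}\tag{6.1}$$

We use two classical theorems.

* **Induction** [D, W3]. Restriction embeds $L^h_{2n}(\mathbb ZG)$ in the product of the groups $L^h_{2n}(\mathbb ZK)$, where $K$ runs over the $2$-hyperelementary subgroups. These are the subgroups $O\rtimes Q$ with $O$ cyclic of odd order and $Q$ a $2$-group.
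* **Sylow detection** [W2]. A degree one normal map between closed oriented manifolds, whose target has finite fundamental group, has zero surgery obstruction if its Sylow $2$-cover does.

By Sylow detection and (6.1),
$$\theta_K=0\quad\text{if }X_K\text{ is homotopy equivalent to a closed smooth manifold.}\tag{6.2}$$

### Quadratic complexes

We use Ranicki's description of surgery obstructions [R]. For a complex $E$ of $\mathbb Z$-free $\mathbb ZK$-modules, put
$$Q_i(E)=H_i(K\times\mathbb Z/2;\,E\otimes_{\mathbb Z}E),$$
where $K$ acts diagonally and $\mathbb Z/2$ exchanges the factors.

Elements of $L^h_{2n}(\mathbb ZK)$ are cobordism classes of finite Poincaré complexes $(E,\psi)$ with $\psi\in Q_{2n}(E)$. A *null-cobordism* consists of a map $j:E\to E'$ to a finite complex and a lift of $\psi$ to the relative group $Q_{2n+1}(j)$, such that Poincaré–Lefschetz duality holds. Since $K$ is finite, duality can be checked over $\mathbb Z$. There the duality map is the slant product with the transfer of the lift from $K\times\mathbb Z/2$ to the trivial group.

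### Signed coverings

A *signed $K$-set* is a finite $K$-set $\Omega$ with an invariant function $\varepsilon:\Omega\to\{\pm1\}$ satisfying $\sum_x\varepsilon(x)=1$. Put
$$e=\sum_x\varepsilon(x)x,\qquad I=\mathbb Z[\Omega]/\mathbb Ze,\qquad B_\Omega=-\sum_x\varepsilon(x)\,x\otimes x\in I\otimes I .$$
The vector $e$ has square $1$ for the diagonal form $\varepsilon$ on $\mathbb Z[\Omega]$. So $I\cong e^\perp$, and $B_\Omega$ is unimodular.

Suppose $L\le K$ preserves a set $\{x,y\}\subset\Omega$, where $x=y$ is allowed. Let $\sigma:L\to\{\pm1\}$ record whether $x$ and $y$ are interchanged, with $\sigma=1$ if $x=y$. Let $L_\sigma\le K\times\mathbb Z/2$ be the graph of $\sigma$. The diagonal of $\widetilde X$ gives a class $\Delta_*[X_L]\in H_{2n}(L_\sigma;C\otimes C)$. Multiplying by $x\otimes y$ and including $L_\sigma$ in $K\times\mathbb Z/2$ gives a class
$$\psi(L,x,y)\in Q_{2n}(I\otimes C).$$

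**Lemma 6.1.** *Suppose that $\theta_{K_x}=0$ for every $x\in\Omega$. Then there is a smooth degree one normal map to $X_K$ whose obstruction is represented, up to sign, by $(I\otimes C,\psi)$, where*
$$\psi=\sum_{\{x,y\}}\varepsilon(x)\varepsilon(y)\,\psi(K_{\{x,y\}},x,y)+\sum_{\varepsilon(x)=-1}\psi(K_x,x,x).\tag{6.3}$$
*The sums run over representatives of the orbits of two-element subsets and of negative points, and $K_{\{x,y\}}$ is the setwise stabilizer. The transfer of $\psi$ to the trivial group is $B_\Omega\otimes\Delta_*[\widetilde X]$.*

*Proof.* Orient the components of $\Omega\times_K\widetilde X$ according to $\varepsilon$. Its projection to $X_K$ is then a degree one normal map of Poincaré complexes. Precompose it with the corresponding signed sum of the normal maps $Y_{K_x}\to X_{K_x}$. These have zero obstruction. By the composition formula [R, II, §4], the obstruction of the composite is the quadratic signature of the projection.

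That signature is computed by the quadratic construction ([R, II, §§1, 4]; see also [CR]). To a stable $K$-map $F:\widetilde X_+\to(\Omega\times\widetilde X)_+$, it naturally assigns a map of $\mathbb ZK$-complexes
$$\psi_F:C\to(\mathbb Z[\Omega\times\Omega]\otimes C\otimes C)_{h\mathbb Z/2}.$$
It vanishes on unstable maps. With the sign convention of [CR], its composite with the $\mathbb Z/2$-norm is $(F\otimes F)\Delta-\Delta F$, and
$$\psi_{F+F'}=\psi_F+\psi_{F'}+[(F\otimes F')\Delta],\qquad \psi_{Fv}=\psi_Fv+(F\otimes F)\psi_v .$$

Take $F$ to be the signed transfer, whose $x$-component is $\varepsilon(x)\,\mathrm{id}$. The Umkehr map of the projection is $Fv$, where $v$ is a stable self-equivalence of $\widetilde X_+$ preserving the fundamental class. The kernel complex is the cone of $F$, which is $I\otimes C$. The term $(F\otimes F)\psi_v$ vanishes on passing to this cone. So the quadratic structure is the image of $\psi_F[X_K]$.

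Split $\Omega\times\Omega$ into its diagonal and the complement. On the complement $\mathbb Z/2$ acts freely, so the norm is an equivalence of $\mathbb ZK$-complexes. That part of $\psi_F$ is therefore determined by $(F\otimes F)\Delta$, whose $(x,y)$-component is $\varepsilon(x)\varepsilon(y)\Delta$. By Shapiro's lemma it contributes the first sum.

By naturality, the $(x,x)$-component is the quadratic construction of the $K_x$-map $\varepsilon(x)\,\mathrm{id}$. This is zero if $\varepsilon(x)=1$. It is $[\Delta]$ if $\varepsilon(x)=-1$, by the sum formula applied to $\mathrm{id}+(-\mathrm{id})$. This gives the second sum.

Finally, the coefficient of $\Delta_*[\widetilde X]$ in the transfer is
$$\sum_{x\ne y}\varepsilon(x)\varepsilon(y)\,x\otimes y+2\sum_{\varepsilon(x)=-1}x\otimes x=e\otimes e-\sum_x\varepsilon(x)\,x\otimes x,$$
which equals $B_\Omega$ in $I\otimes I$. ∎

If $(I\otimes C,\psi)$ is null-cobordant, surgery makes $X_K$ homotopy equivalent to a closed smooth manifold. Then $\theta_K=0$ by (6.2). The next two sections construct such null-cobordisms.

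## 7. The first null-cobordism

**Lemma 7.1.** *The class $\psi$ of (6.3) maps to zero in $Q_{2n}(I\otimes D)$. Suppose in addition that $|G|$ is odd, or that every $G$-conjugate of $z$ lying in $K$ acts trivially on $\Omega$. Then $I\otimes C\to I\otimes D$ underlies a null-cobordism of $(I\otimes C,\psi)$.*

*Proof.* For each nontrivial $L$ occurring in (6.3), choose Sylow subgroups $L_p$ and integers $c_p$ with $\sum c_p[L:L_p]=1$. Then $\psi(L,x,y)=\sum c_p\psi(L_p,x,y)$. So we may treat terms in which $L$ is a $p$-group. After conjugation in $G$ we have $L\le P$, and we may replace the $L$-space $\widetilde X$ by $M_P$.

Put $U=(\widetilde X'\times\widetilde X)\cup(\widetilde X\times\widetilde X')$. Then
$$C_*(U)\to C\otimes C\to D\otimes D$$
is a cofibre sequence. To lift $\psi(L,x,y)$ to the relative group, it is enough to deform the diagonal $L_\sigma$-equivariantly into $U$.

*Step 1: the deformation.* There is a continuous map $\phi:V'\to V'$ with
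$$\phi^{-1}(0)=\{0\},\qquad \phi(lv)=\sigma(l)\,l\phi(v)\quad(l\in L).$$
If $\sigma=1$, take the identity. Otherwise $p=2$, and the character of $V'$ is supported on $\langle z\rangle$, with $z$ acting as $-1$. There are two possibilities.

* If $z\notin L$ or $\sigma(z)=1$, then $V'\cong V'\otimes\sigma$. Take $\phi$ to be a complex linear isomorphism.
* If $z\in L$ and $\sigma(z)=-1$, then $V'\otimes\sigma$ has a nonzero fixed vector $v_0$. Take $\phi(v)=|v|v_0$.

For $(u,v)\in S(V'\oplus V')$ and $0\le s\le1$, define
$$h_s(u,v)=\big([u+s\phi(v),v],\ [u-s\phi(v),v]\big)\in S(V)\times S(V),$$
where brackets denote rescaling to unit length. This homotopy is $L_\sigma$-equivariant, and $h_0$ is the diagonal. The vectors $u+\phi(v)$ and $u-\phi(v)$ never vanish together.

Lift $h_s$ to a homotopy $M_P\to M_P\times M_P$ of the diagonal, using parallel transport for an invariant connection. The lifted homotopy ends in $U$. This proves the first assertion.

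*Step 2: the transfer of the lift.* Under the additional hypothesis every $\phi$ is a complex linear isomorphism. Forget the group action. All such $\phi$ are isotopic, so all the deformations give the same class $\delta\in H_{2n}(U)$.

This class is $G$-invariant, because for $\phi=\mathrm{id}$ the deformation can be made $G$-equivariantly on $\widetilde X$. It is invariant under exchange of the factors, which replaces $\phi$ by $-\phi$. By the last computation in Lemma 6.1, the transfer of our lift of $\psi$ is $B_\Omega\otimes\delta$. Since $B_\Omega$ is unimodular, it remains to show that $\delta$ gives duality for $C\to D$ over $\mathbb Z$.

*Step 3: duality.* Identify $\widetilde X$ with $S(V)\times S^n$. The pair and the class $\delta$ are then products of the corresponding data for $S(V)$ with the closed manifold $S^n$. So consider
$$C_*(S(V))\to C_*(S(V),\{u\ne0\})$$
as a pair of dimension $2d$. The target has homology $\mathbb Z$ in degrees $d$ and $n$. The cone has homology $\mathbb Z$ in degrees $d$ and $1$.

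Degrees $n$ and $1$ are paired by Poincaré duality for $S(V)$. In degree $d$, the pairing is the linking number of the great spheres $\{u=v\}$ and $\{u=-v\}$. Equivalently, it is the degree of $(u,v)\mapsto(u+v,u-v)$, up to sign. This is $\pm1$, so duality holds. ∎

**Corollary 7.2.** *Let $K\le G$ be $2$-hyperelementary. Then $\theta_K=0$ in each of these cases:*

(a) *$|G|$ is odd, or $K$ contains no $G$-conjugate of $z$;*

(b) *$z$ is a central element of $K$.*

*Proof.* Assume $K\ne1$, and let $K_p$ denote its Sylow subgroups.

(a) The indices $[K:K_p]$ have greatest common divisor $1$. So there is a signed $K$-set whose orbits have the form $K/K_p$. Apply (6.1) and Lemmas 6.1 and 7.1.

(b) Use orbits $K/(K_p\langle z\rangle)$ instead. The obstructions of the stabilizers vanish by (6.1), (6.2) and Proposition 5.1(c). The only conjugate of $z$ in $K$ is $z$, since distinct conjugates do not commute, and $z$ acts trivially on these orbits. ∎

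## 8. The second null-cobordism

A $2$-hyperelementary subgroup not covered by Corollary 7.2(a) is conjugate to one of the form
$$K=O\rtimes Q,\qquad z\in Q\le P,$$
where $P$ is the chosen Sylow $2$-subgroup.

**Proposition 8.1.** *For such $K$ we have $\theta_K=0$.*

*Proof.* The plan is to split off the upper half of the kernel complex and use it as a null-cobordism.

*Step 1: the signed set.* Let $\Omega_0$ be the $K$-conjugacy class of $z$, with base point $x_0=z$. The group $Q$ fixes $x_0$, and $z$ fixes no other point. Let $\Omega_1$ be the $Q$-set $\Omega_0\setminus\{x_0\}$, regarded as a $K$-set through $K\to Q$. Put $\Omega=\Omega_0\sqcup\Omega_1$, with sign $+1$ on $\Omega_0$ and $-1$ on $\Omega_1$.

Stabilizers in $\Omega_0$ are conjugate to $C_K(z)$. Stabilizers in $\Omega_1$ contain no conjugate of $z$. By Corollary 7.2, Lemma 6.1 applies.

As a $Q$-module, $I$ is the permutation module on $\Omega\setminus\{x_0\}$. Define a *test subgroup* to be either an odd Sylow subgroup of $K$, or a stabilizer $Q_x$ with $x\ne x_0$. Such a $Q_x$ does not contain $z$, so it has at most one involution. Thus Lemma 4.2(b) and Proposition 5.1(b) apply to every nontrivial test subgroup, after conjugation. Restriction to Sylow subgroups and Frobenius reciprocity give two facts.

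* **(T1)** If $\gamma\in H^i(K;\mathbb Z)$, $i>0$, vanishes on all test subgroups, then $\gamma\cdot\mathrm{id}_I=0$ in $\operatorname{Ext}^i_{\mathbb ZK}(I,I)$.
* **(T2)** If a $\mathbb ZK$-complex $E$ with finitely generated total homology is perfect over all test subgroups, then $I\otimes E$ is perfect.

*Step 2: a basis of $H^n(\widetilde X)$.* Let $\tau:H^n(\widetilde X;\mathbb Z)\to H^{2d}(K;\mathbb Z)$ be the transgression. Let $a_2$ be the pullback of the orientation class of the base sphere. Let $b_2$ be a class restricting to the orientation class of the fibre sphere. On each test subgroup $Q_x$, the representation $V$ has a fixed vector and $W$ is free. So $\tau a_2$ restricts to zero, and $\tau b_2$ restricts to the Euler class of $W$.

Over an odd Sylow subgroup $K_p$, the space $\widetilde X$ is equivalent to a product of two linear spheres, one with a fixed point and one free. Let $a_p$ and $b_p$ be the respective orientation classes. Change the sign of $a_p$ if necessary, so that the basis $(a_p,b_p)$ has the same orientation as $(a_2,b_2)$.

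The map $SL_2(\mathbb Z)\to SL_2(\mathbb Z/2|K|)$ is onto. So there is a basis $(a,b)$ congruent to $(a_p,b_p)$ modulo the $p$-part of $2|K|$, for every $p\mid|K|$.

Define $\beta\in H^{2d_0}(K;\mathbb Z)$ by its primary parts. Its $p$-part is that of $c_{d_0}(\mathcal V_0)$ if $p$ is odd and $V|_{K_p}$ is free. Otherwise it is that of $c_{d_0}(\mathcal W_0)$. On every test subgroup, $\beta$ is the Euler class of a free representation, $\tau a=0$, and $\tau b=\beta^t$. By (T1),
$$\tau a\cdot\mathrm{id}_I=0,\qquad \tau b\cdot\mathrm{id}_I=\beta^t\cdot\mathrm{id}_I.\tag{8.1}$$

*Step 3: splitting the kernel complex.* For $\gamma\in H^i(K;\mathbb Z)$, let $E(\gamma)$ be the fibre of $\gamma:\mathbb Z\to\mathbb Z[i]$ in the derived category. Over a test subgroup, $E(\beta)$ is the chain complex of a free linear sphere. So $I\otimes E(\beta)$ is perfect by (T2). The complex
$$E_0:=I\otimes E(\tau b)\simeq I\otimes E(\beta^t)$$
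is an iterated extension of $t$ even shifts of $I\otimes E(\beta)$. By the choice of $t$ it is finite. Its homology is $\mathbb Z$-free and lies in degrees $0$ and $n$. So it is equivalent to a projective complex in degrees $0,\dots,n$.

Truncating $C$ above degree $n$ and pushing out along $b:H_n(C)\to\mathbb Z$ gives a map $C\to E(\tau b)$. Let $E_1$ be the fibre of the resulting map $I\otimes C\to E_0$. It is finite, with homology $I$ in degrees $n$ and $2n$. We identify $H_n(E_1)$ with $I$ by means of $a$. For dimension reasons the connecting map $E_0\to E_1[1]$ is zero, so
$$I\otimes C\simeq E_0\oplus E_1 .$$

Consider classes
$$\pi\in H^n(X_K;\operatorname{End}I)=[I\otimes C,\,I[n]].$$
Say that $\pi$ *extends* $c\in H^n(\widetilde X)$ if its pullback to $\widetilde X$ is $c\otimes\mathrm{id}_I$. Define
$$\mu(\pi)=\pi_*\psi\in\mathcal Q:=Q_{2n}(I[n]).$$

Suppose that $\pi$ extends $a$. Its restriction to $E_1$ is the truncation $E_1\to I[n]$. Its restriction to $E_0$ lifts through this truncation, as $E_0$ has dimension $n$. So $\pi$ lifts to a retraction $j:I\otimes C\to E_1$. The truncation induces an isomorphism $Q_{2n}(E_1)\cong\mathcal Q$, under which $j_*\psi$ corresponds to $\mu(\pi)$.

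If also $\mu(\pi)=0$, then $\psi$ lifts to $Q_{2n+1}(j)$, and any lift is a null-cobordism. To see this, work over $\mathbb Z$. The map $j_*$ is split surjective on homology, with kernel $I\otimes(H_0\oplus\ker a)$. The image of $j^*$ is $I^*\otimes(\mathbb Za\oplus H^{2n})$. Poincaré duality for $B_\Omega\otimes\Delta_*[\widetilde X]$ carries the latter isomorphically onto the former, since $a\cup a=0$. This is exactly Poincaré–Lefschetz duality for $j$.

It remains to find a class $\pi$ that extends $a$ and has $\mu(\pi)=0$.

*Step 4: reduction modulo 2.* The group $\mathcal Q$ is the group of coinvariants of $I\otimes I$ under $K$ and the signed exchange of factors. The module $I$ is a direct summand of $\mathbb Z[\Omega]$. So $\mathcal Q$ is a direct summand of a sum of copies of $\mathbb Z$ and $\mathbb Z/2$, one for each orbit in $\Omega\times\Omega$. In particular $2\mathcal Q$ is torsion-free.

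If $\pi$ extends $a$, the transfer of $\mu(\pi)$ to the trivial group is $\langle a\cup a,[\widetilde X]\rangle B_\Omega=0$. So $\mu(\pi)$ is torsion. It is therefore enough to arrange that $\mu(\pi)\in2\mathcal Q$.

*Step 5: choosing $\pi$.* We combine three classes. Put $m=|O|$, which is odd.

First, by (8.1) and the Serre spectral sequence, some class $\pi_1$ extends $a$.

Second, take one $x$ from each $Q$-orbit in $\Omega\setminus\{x_0\}$. The group $Q_x$ fixes a point of $S(0\oplus V')\subset S(V)$. The equivariant Thom class of this point pulls back to a class in $H^n(X_{Q_x},X'_{Q_x};\mathbb Z)$ whose image in $H^n(\widetilde X)$ is $a_2$. Multiply it by the coordinate projection $I\to\mathbb Zx\subset I$, transfer from $Q_x$ to $K$, and sum over the chosen $x$.

The coordinate projections sum to $\mathrm{id}_I$, and $[K:Q]=m$. So the resulting class $\pi_2$ extends $ma_2$. It factors through $I\otimes D$, so $\mu(\pi_2)=0$ by the first assertion of Lemma 7.1.

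Third, the class $m(a-a_2)/2$ is integral and divisible by $|K|$. By transfer from the trivial group, some class $\pi_3$ extends it.

Now put
$$\pi=(1-m)\pi_1+\pi_2+2\pi_3 .$$
This class extends $a$, and it is congruent to $\pi_2$ modulo $2$. Since $\mu$ is a quadratic function, $\mu(\pi)\equiv\mu(\pi_2)=0$ modulo $2\mathcal Q$. By Step 4, $\mu(\pi)=0$.

So $(I\otimes C,\psi)$ is null-cobordant, and $\theta_K=0$. ∎

## 9. End of the proof of Theorem 1

By Corollary 7.2 and Proposition 8.1, $\theta_K=0$ for every $2$-hyperelementary subgroup $K$. The induction theorem gives $\theta_G=0$.

Since $2n\ge6$, the map $Y\to X$ is normally bordant to a homotopy equivalence $M\to X$, where $M$ is a closed smooth manifold. The group $G$ acts freely, smoothly and homologically trivially on the universal cover $\widetilde M$.

By §6, the homotopy equivalence $\widetilde M\to\widetilde X$ is normally bordant to the identity of $S^n\times S^n$. Since $L_{2n+1}(\mathbb Z)=0$, surgery turns this bordism into an $h$-cobordism. Hence $\widetilde M$ is diffeomorphic to $S^n\times S^n$, and (3) implies (1). ∎
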